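\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dm}{\mathrm{d}\mu}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Convergence and degeneration of invariant Ricci flow]{Global convergence and degeneration of locally $\mathbb{R}^{1}$-invariant solutions of Ricci flow over hyperbolic surfaces}
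\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Invariant metrics on circle bundles $\mathcal{S}^{1}\hookrightarrow\M\rightarrow\B^{2}$, with $\B$ of genus at least two, are the natural models for Ricci flow on manifolds of type $H^{2}\times\mathbb{R}$ and $\widetilde{\mathrm{SL}}_{2}(\mathbb{R})$. Knopf proved that the hyperbolic product solutions are asymptotically stable. We prove convergence for all invariant initial data on all such bundles: the rescaled base tends to a complete hyperbolic surface of full area, possibly with cusps. On every bundle, cusps do form for an open set of invariant data, whose diameters grow at least like $t^{1/2}\log t$. This gives a negative answer to Bamler's question whether the diameter must be $\mathcal{O}(t^{1/2})$ on a geometric $3$-manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about collapsing immortal solutions of Ricci flow in dimension three rests on a theorem of Lott \cite{Lott10}. If the curvature is $\mathcal{O}(t^{-1})$ and the diameter is $\mathcal{O}(t^{1/2})$, then the rescaled solution, lifted to the universal cover, tends to a homogeneous expanding soliton. Bamler \cite{Bamler} proved that the curvature hypothesis always holds. He asked whether the diameter hypothesis holds whenever the geometric decomposition of the manifold has a single piece \cite[Question~1.7]{Bamler}.

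For hyperbolic manifolds, an affirmative answer follows from Perelman's work. Lott \cite{Lott26} has recently obtained one for the geometries $\mathbb{R}^{3}$, $\mathrm{Nil}$, and $\mathrm{Sol}$. He points out that $H^{2}\times\mathbb{R}$ and $\widetilde{\mathrm{SL}}_{2}(\mathbb{R})$ remain, and that for these the long-time behavior is not known even for circle-invariant solutions. Those solutions are our subject. We begin by recalling their equations from \cite{Knopf, Lott10}.

Throughout, $\B$ is a closed connected oriented surface of genus $\gamma\geq2$ and Euler characteristic $\chi$. We let $\M\rightarrow\B$ be a principal $\mathbb{R}/\mathbb{Z}$-bundle, of any Euler number, with infinitesimal generator $X$. In a local trivialization, an invariant metric has the form
\[
\mathbf{\bar g}=\bar g+e^{2u}(dx+\bar A)^{2},
\]
where $\bar g$ is a metric and $u$ a function on $\B$, and $\bar A$ is the local potential of a connection. Every $\mathbb{R}^{1}$-invariant metric on $\mathbb{R}\times\B$ descends to such a metric on the trivial bundle. Let $\mathbf{\bar g}(t)$ evolve by Ricci flow, starting at $t=1/2$, and set
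\[
\mathbf{g}=\frac{\mathbf{\bar g}}{2t},\qquad g=\frac{\bar g}{2t},\qquad A=\frac{\bar A}{\sqrt{2t}},\qquad\tau=\frac12\log(2t).
\]
Let $\dm$ and $R=2K$ be the area form and scalar curvature of $g$. Define a function $p$ on $\B$ by $e^{u}\,dA=p\,\dm$. Modulo equivariant diffeomorphisms of $\M$, Ricci flow is equivalent to the following system for $\mathbf{g}=(g,A,u)$:
\begin{subequations}\label{flow}
\begin{align}
\partial_\tau g&=(p^{2}-R-2)\,g+2\,du\otimes du,\label{flow-g}\\
\partial_\tau A&=e^{-u}\ast(dp+p\,du)-A,\label{flow-A}\\
\partial_\tau u&=\Delta u-\tfrac12p^{2}.\label{flow-u}
\end{align}
\end{subequations}
This is the $\varkappa$-rescaled locally $\mathbb{R}^{1}$-invariant Ricci flow of \cite{Knopf} with $n=2$ and $\varkappa=-1$, except that our constants make hyperbolic metrics have $K=-1$. We call a solution a \emph{warped product} if $p=0$. We measure the distance from equilibrium by
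\begin{equation}\label{defH}
\cH=\int_{\B}\left(|S|+2|\nabla u|^{2}\right)\dm,\qquad\text{where}\qquad S=R+2-|\nabla u|^{2}.
\end{equation}

\begin{example}\label{product}
On the trivial bundle, $(g,0,u)$ is stationary if $g$ is hyperbolic and $u$ is constant. Knopf \cite[Theorem~1]{Knopf} proved that each such point has a little-H\"older neighborhood in which all solutions converge exponentially to points of the same kind. His theorem gives no estimate for the size of that neighborhood.
\end{example}

\begin{example}\label{step}
Let $h$ be a hyperbolic metric with a separating simple closed geodesic of small length $\ell$, all other simple closed geodesics having length at least $1$. Let $r$ be the signed distance to that geodesic. Let $\psi$ equal $0$ on one side and $1$ on the other, except in the band $|r|\leq1$, where it is a fixed monotone function of $r$ with $|\nabla\psi|\leq1$. For $0\leq\delta\leq1$, the warped product $(h,0,\delta\psi)$ differs from a stationary point by $\mathcal{O}(\delta)$ in every $C^{k}$ norm. Its defect $\cH$ is comparable to $\delta^{2}\ell$.
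\end{example}

Our aim is to remove the smallness hypothesis from Knopf's theorem in total dimension three, and to allow nontrivial bundles. The closest earlier result is due to Lott and \v{S}e\v{s}um \cite[Theorem~1.1]{LS}, who treat warped products. They prove long-time existence and the $\mathcal{O}(t^{-1})$ curvature bound. They also show that $K\rightarrow-1$ and $\nabla u\rightarrow0$ on the thick part of $(\B,g(\tau))$. They leave open whether the solution has a limit and whether a thin part can persist. Further local stability results are in \cite{Williams}. Global results for related systems on surfaces are in \cite{BR, GW, Streets}, and for bundles over a circle in \cite{LS, Wood}.

Linearization is not well suited to the global problem. The stationary points form a noncompact family, and the spectral gap tends to zero as a separating geodesic is pinched. We use instead the method of \L ojasiewicz and Simon \cite{Simon}, which has been applied to Teichm\"uller harmonic map flow near nondegenerate limits in \cite{KRT}. Our main tool is an inequality of \L ojasiewicz type for $\cH$ whose constant is \emph{independent of the conformal structure}. It gives convergence. It also limits how far $u$ can move, and this is what forces some solutions to degenerate.

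To state the results, call a finite set $\Gamma$ of disjoint, essential, pairwise nonisotopic simple closed curves in $\B$ a \emph{multicurve}. It may be empty. Let $\cU\subseteq\B$ be an open set with a complete hyperbolic metric. We say that $\cU$ is obtained by \emph{pinching} $\Gamma$ if there is a compact subsurface $\cC\subseteq\cU$ such that $\cU\setminus\cC$ is a union of cusps and $\B\setminus\cC$ is a union of disjoint annuli whose cores are the curves of $\Gamma$. The components of $\cU$ then correspond to those of $\B\setminus\Gamma$, and $\cU=\B$ exactly when $\Gamma=\emptyset$.

\begin{theorem}\label{Convergence}
For every smooth invariant initial metric on $\M$, the solution of \eqref{flow} exists for all $\tau\geq0$. There are an open set $\cU\subseteq\B$, a complete hyperbolic metric $g_\infty$ on $\cU$ of area $2\pi|\chi|$, and a locally constant function $u_\infty$ on $\cU$ with the following properties.
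\begin{enumerate}
\item As $\tau\rightarrow\infty$, one has $(g,A,u)\rightarrow(g_\infty,0,u_\infty)$ in $C^{\infty}_{\mathrm{loc}}(\cU)$ and $\cH=\mathcal{O}(\tau^{-2})$.
\item $(\cU,g_\infty)$ is obtained by pinching a multicurve $\Gamma$. The quantity $t^{-1/2}\diam(\M,\mathbf{\bar g}(t))$ is bounded if $\Gamma=\emptyset$ and tends to infinity otherwise.
\item Suppose that $\Gamma=\emptyset$, or more generally that $u_\infty$ takes different values on the two sides of each curve of $\Gamma$. Then the convergence is exponentially fast in every $C^{k}$ norm on compact subsets of $\cU$. If in addition $\Gamma\neq\emptyset$, there is $c>0$ such that for all large $t$,
\begin{equation}\label{diam}
\diam(\M,\mathbf{\bar g}(t))\geq c\,t^{1/2}\log t.
\end{equation}
\end{enumerate}
\end{theorem}

Here $A$ is computed in any fixed local trivialization. No subsequences or further diffeomorphisms are needed. For warped products, we have explicit criteria for the two outcomes.

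\begin{theorem}\label{Criteria}
There is $C=C(\gamma)$ with the following property. Let $(g_0,A_0,u_0)$ be a warped product with $S\geq-1$, $\osc u_0\leq1$, and defect $\cH_0\leq1$. Let $\ell$ be the systole of the hyperbolic metric conformal to $g_0$.
\begin{enumerate}
\item If $\ell>C\cH_0^{1/2}$, then $\Gamma=\emptyset$.
\item If $\min_{c\in\mathbb{R}}\int_\B(u_0-c)^{2}\,\dm_0>C\cH_0^{1/2}$, then $u_\infty$ is not constant, and so $\Gamma\neq\emptyset$.
\end{enumerate}
\end{theorem}

In Example~\ref{step}, the base therefore converges on all of $\B$ if $\delta<c\sqrt\ell$ and degenerates if $\delta>C\sqrt\ell$. In particular, the radius of Knopf's neighborhood of $(h,0,0)$ is $\mathcal{O}(\sqrt\ell)$. The example also shows that neither exponent $1/2$ in Theorem~\ref{Criteria} can be increased. Finally, degeneration occurs on every bundle and is stable among invariant metrics.

\begin{theorem}\label{Degeneration}
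Let $\Gamma_0$ be a nonempty multicurve each of whose curves borders two different components of $\B\setminus\Gamma_0$. On every bundle $\M\rightarrow\B$, there is a nonempty $C^\infty$-open set of invariant initial metrics for which $\Gamma$ is isotopic to $\Gamma_0$ and $u_\infty$ takes different values on different components of $\cU$. These solutions satisfy \eqref{diam}.
\end{theorem}

The manifold $\M$ has type $H^{2}\times\mathbb{R}$ if its Euler number is zero and type $\widetilde{\mathrm{SL}}_{2}(\mathbb{R})$ otherwise. So Bamler's question has a negative answer for both remaining geometries. The same is true of \cite[Question~1.6]{Bamler}, which asks whether the decomposition produced by the flow is minimal and which is equivalent to it on these manifolds. We make no claim about bases of higher dimension or about metrics without symmetry.

The paper is arranged as follows. In Section~\ref{Theory}, we prove the \L ojasiewicz inequality, which does not involve the flow. In Section~\ref{General}, we derive estimates for arbitrary data and prove Theorem~\ref{Convergence}. In Section~\ref{Uniform}, we make the estimates uniform and prove Theorems~\ref{Criteria} and~\ref{Degeneration}.

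\section{A \L ojasiewicz inequality for degenerating surfaces}\label{Theory}

In this section, $g$ is any metric and $u$ any smooth function on $\B$. Besides \eqref{defH}, we use
\[
E=\int_\B|\nabla u|^{2}\,\dm,\qquad\cD=\int_\B\left(|S|+|\nabla u|^{4}+(\Delta u)^{2}\right)\dm.
\]
Let $h$ be the hyperbolic metric conformal to $g$. Recall that $E$ is conformally invariant, so it may be computed with $h$.

\subsection{Comparison with the hyperbolic metric}

Since $2(K+1)=S+|\nabla u|^{2}$, one has
\begin{equation}\label{GB}
\int_\B|K+1|\,\dm\leq\cH\qquad\text{and hence}\qquad\bigl|\Area(\B,g)-2\pi|\chi|\bigr|\leq\cH
\end{equation}
by Gauss--Bonnet. The next lemma contains the Ahlfors--Schwarz lemma and an integral variant of it.

\begin{lemma}\label{Schwarz}
If $K\geq-\kappa$, then $h\leq\kappa g$. With no curvature hypothesis, $\dm\leq\dm_h+\nu$ for a nonnegative measure $\nu$ of total mass at most $\cH$.
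\end{lemma}

\begin{proof}
Write $g=e^{2w}h$, so that $\Delta_hw=-1-Ke^{2w}$. Evaluating at a minimum of $w$ gives the first claim. For the second, rewrite the equation as
\[
\dm-\dm_h=\Delta_hw\,\dm_h+(K+1)\,\dm.
\]
Multiply by $\vartheta(w)$, where $\vartheta$ is smooth and nondecreasing with values in $[0,1]$, and integrate. Since $\int\vartheta(w)\Delta_hw\,\dm_h\leq0$, we get $\int\vartheta(w)(\dm-\dm_h)\leq\cH$. Now let $\vartheta$ tend to the indicator function of $(0,\infty)$.
\end{proof}

\subsection{Collars}\label{Collars}

We recall the collar theorem \cite[Chapter~4]{Buser}. Fix $\ell_0=1/10$, and call a primitive closed $h$-geodesic $\alpha$ \emph{short} if its length $\ell_\alpha$ is less than $\ell_0$. Short geodesics are simple, and there are at most $3\gamma-3$ of them. They have disjoint collars
\[
\{|r|\leq W_\alpha\},\qquad h=dr^{2}+\ell_\alpha^{2}\cosh^{2}r\,d\theta^{2},\qquad\theta\in\mathbb{R}/\mathbb{Z},
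\]
where $\sinh W_\alpha\sinh(\ell_\alpha/2)=1$. In particular, $W_\alpha\geq\max\{3,\log(1/\ell_\alpha)\}$. A point with $\inj_h<\ell_0/2$ lies in one of these collars and satisfies $\sinh\inj_h=\sinh(\ell_\alpha/2)\cosh r$. It follows that $\inj_h\geq\ell_0/2$ outside the sets $\{|r|<W_\alpha-1\}$, and that
\begin{equation}\label{thin}
\Area_h\{\inj_h<\iota\}\leq C(\gamma)\,\iota\qquad(0<\iota\leq\ell_0/2).
\end{equation}
Let $\Omega_\alpha$ be the band $\{|r|\leq1\}$, whose $h$-area is $2\ell_\alpha\sinh1$. For $0<\varepsilon\leq\ell_0$, define
\[
\Omega(\varepsilon)=\bigcup_{\ell_\alpha<\varepsilon}\Omega_\alpha\qquad\text{and}\qquad\lambda(\varepsilon)=\sum_{\ell_\alpha<\varepsilon}\ell_\alpha\leq(3\gamma-3)\varepsilon.
\]

The following Poincar\'e inequality is in the spirit of the eigenvalue estimates of Schoen, Wolpert, and Yau \cite{SWY}. What we need beyond those estimates is the second bound, which has no factor $1/\varepsilon$.

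\begin{lemma}\label{Poincare}
For each $\varepsilon\in(0,\ell_0]$, there is a function $u_\varepsilon$, locally constant on the complement of the geodesics with $\ell_\alpha<\varepsilon$ and with values in $[\min u,\max u]$, such that
\[
\int_\B(u-u_\varepsilon)^{2}\,\dm_h\leq\frac{CE}{\varepsilon}\qquad\text{and}\qquad\int_{\Omega(\varepsilon)}(u-u_\varepsilon)^{2}\,\dm_h\leq CE.
\]
Here $C$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
All computations use $h$. Cut $\B$ along all short geodesics into pieces $P_k$. Let $P_k'$ be the connected set obtained from $P_k$ by removing the sets $\{|r|<W_\alpha-1\}$.

A maximal $(\ell_0/4)$-separated subset of $P_k'$ has at most $C$ points, and the discs of radius $\ell_0/4$ about them cover $P_k'$. The concentric discs of radius $\ell_0/2$ are embedded. Any two of them are joined by a chain in which consecutive discs share a disc of radius $\ell_0/4$. Applying the Poincar\'e inequality in each, we obtain $m_k\in[\min u,\max u]$ such that $\int_{P_k'}(u-m_k)^{2}\,\dm_h\leq CE$.

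On a half collar $\{0\leq r\leq W\}\subseteq P_k$, let $y=\min\{W-r,1\}\,(u-m_k)$. Integration by parts gives
\[
\int_0^{W}y^{2}\cosh r\,dr=-2\int_0^{W}y\,y_r\sinh r\,dr.
\]
By Cauchy--Schwarz, $\int y^{2}\cosh r\,dr\leq4\int y_r^{2}\cosh r\,dr$. We integrate in $\theta$ and use the estimate on $P_k'$, which contains $\{W-1\leq r\leq W\}$. The result is
\begin{equation}\label{piece}
\int_{P_k}(u-m_k)^{2}\,\dm_h\leq CE.
\end{equation}

Suppose that $P_k$ and $P_l$ lie on the sides $r>0$ and $r<0$ of $\alpha$. For $0<r<1$, write
\[
m_k-m_l=[m_k-u(r,\theta)]+[u(r,\theta)-u(-r,\theta)]+[u(-r,\theta)-m_l].
\]
Square this and integrate over the half band, where $\dm_h$ is comparable to $\ell_\alpha\,dr\,d\theta$. By \eqref{piece},
\begin{equation}\label{jump}
\ell_\alpha(m_k-m_l)^{2}\leq CE.
\end{equation}

Now cut $\B$ only along the geodesics with $\ell_\alpha<\varepsilon$. On each resulting component, let $u_\varepsilon$ equal $m_k$ for one of the pieces $P_k$ that it contains. Any other piece in that component is reached by crossing at most $3\gamma-3$ geodesics of length at least $\varepsilon$. So \eqref{jump} gives $(m_l-u_\varepsilon)^{2}\leq CE/\varepsilon$ on every $P_l$. Both claims follow from this and \eqref{piece}, because $\Area_h\B\leq C$ and $\Area_h\Omega(\varepsilon)\leq C\varepsilon$.
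\end{proof}

\subsection{The inequality}

\begin{lemma}\label{Loj}
Suppose that $\osc u\leq L$. Then for every $\varepsilon\in(0,\ell_0]$,
\begin{equation}\label{Loj1}
\cH^{2}\leq C(\gamma,L)\,\cD\left(\lambda(\varepsilon)+\frac{\cH}{\varepsilon}\right).
\end{equation}
Consequently, if $\cH\leq B$, then
\begin{equation}\label{Loj2}
\cH^{3/2}\leq C(\gamma,L,B)\,\cD.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Omega=\Omega(\varepsilon)$ and $E_\Omega=\int_\Omega|\nabla u|^{2}\,\dm$. Let $\varphi=|r|$ on $\Omega$ and $\varphi=1$ elsewhere. The function $\varphi^{2}(u-u_\varepsilon)$ is Lipschitz on $\B$, so
\[
\int_\B\varphi^{2}|\nabla u|^{2}\,\dm=-\int_\B\varphi^{2}(u-u_\varepsilon)\Delta u\,\dm-2\int_\Omega\varphi\,(u-u_\varepsilon)\langle\nabla\varphi,\nabla u\rangle\,\dm.
\]
The last integral is conformally invariant, and $|\nabla\varphi|_h\leq1$. By Lemma~\ref{Poincare}, it is at most $C(EE_\Omega)^{1/2}$ in absolute value. Lemmas~\ref{Schwarz} and~\ref{Poincare} also give
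\[
\int_\B(u-u_\varepsilon)^{2}\,\dm\leq\frac{CE}{\varepsilon}+L^{2}\cH\leq\frac{C\cH}{\varepsilon}.
\]
Therefore
\[
E\leq E_\Omega+C(EE_\Omega)^{1/2}+C\cD^{1/2}(\cH/\varepsilon)^{1/2},
\]
and so $E\leq CE_\Omega+C\cD^{1/2}(\cH/\varepsilon)^{1/2}$. By Cauchy--Schwarz and Lemma~\ref{Schwarz},
\[
E_\Omega\leq\cD^{1/2}(\Area_g\Omega)^{1/2}\leq C\cD^{1/2}(\lambda(\varepsilon)+\cH)^{1/2}.
\]
Finally, $\int|S|\,\dm\leq\min\{\cD,\cH\}\leq\cD^{1/2}\cH^{1/2}$. These estimates together prove \eqref{Loj1}. If $\cH>0$, the choice $\varepsilon=\ell_0(\cH/B)^{1/2}$ gives \eqref{Loj2}.
\end{proof}

\section{Rescaled flow with arbitrary initial data}\label{General}

\subsection{Bounds for the fibers}

The maximum principle bounds $u$ from above, but \eqref{flow-u} gives no obvious lower bound. We obtain one by combining two known devices. The first is the heat flow of closed $1$-forms, as used by Ilmanen and Knopf \cite{IK}. The second is the existence of bounded primitives on the hyperbolic plane; compare \cite{Gromov}.

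On the universal cover $\widetilde\B$, the curvature form $dA(0)$ has a primitive $\beta$ that is bounded together with all its covariant derivatives. Indeed, $dA(0)$ is a constant multiple of $\dm_h$ plus an exact form on $\B$. In the upper half plane, $\dm_h=d(dz_1/z_2)$, and $dz_1/z_2$ has unit length and bounded derivatives.

\begin{lemma}\label{ubound}
For any such $\beta$, and as long as the solution exists,
\[
-\frac12\log\sup_{\widetilde\B}\left(e^{-2u_0}+|\beta|_{g_0}^{2}\right)\leq u\leq\max u_0.
\]
Moreover, the universal cover $\widetilde\M$ carries functions $y(\cdot,t)$ with $Xy=1$ and $|\nabla y|_{\mathbf{\bar g}(t)}$ bounded independently of $t$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{flow-u}. For the rest, we work with the unmodified Ricci flow $\mathbf{\bar g}(t)$ lifted to $\widetilde\M$, a principal $\mathbb{R}$-bundle over $\widetilde\B$.

Let $\omega=dx+A(0)$ be the initial connection form. Then $\omega-\beta$ is closed, so it equals $dy_0$ for a function $y_0$. Initially $Xy_0=1$ and $|\nabla y_0|^{2}=e^{-2u_0}+|\beta|^{2}$. On any compact time interval, the lifted metrics have bounded geometry, and $\Delta y_0$ is $X$-invariant and bounded with all its derivatives. So the heat equation $\partial_ty=\Delta y$ has a unique solution with initial value $y_0$ for which $y-y_0$ is bounded there, and its derivatives are bounded too. By uniqueness, $y-y_0$ is $X$-invariant. Thus $Xy=1$.

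Along Ricci flow, $(\partial_t-\Delta)|\nabla y|^{2}=-2|\nabla^{2}y|^{2}$. Hence $\sup|\nabla y|$ does not increase. The lower bound follows from $1=Xy\leq|X||\nabla y|$ and $|X|=e^{u}$.
\end{proof}

\begin{lemma}\label{Killing}
Suppose that $\osc u\leq L$ and that $\mathbf{g}$ satisfies $|\nabla^{j}\Rm|\leq\Lambda$ for $0\leq j\leq k$. Then the norms $\|\nabla u\|_{C^{k+1}}$, $\|p\|_{C^{k+1}}$, and $\|R\|_{C^{k}}$ on $(\B,g)$ are at most $C(k,L,\Lambda)$.
\end{lemma}

\begin{proof}
Let $\xi$ be the constant multiple of $X$ whose $\mathbf{g}$-length is $e^{u}$. It is a Killing field, hence a Jacobi field along every geodesic. Along a geodesic, $|\xi''|\leq C\sup|\xi|$, which implies $|\nabla\xi|\leq C\sup|\xi|$. The identity $\nabla^{2}\xi=\Rm\ast\,\xi$ gives the same bound for derivatives of order up to $k+2$.

Since $\sup|\xi|\leq e^{L}\inf|\xi|$, the function $u=\log|\xi|$ and the unit field $e_0=\xi/|\xi|$ have bounded derivatives of orders $1,\ldots,k+2$. Now $de_0^{\flat}=du\wedge e_0^{\flat}+p\,\dm$. By O'Neill's formula, $K$ is the horizontal sectional curvature plus $3p^{2}/4$. The O'Neill tensors are components of $\nabla e_0$, so these bounds descend to $\B$.
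\end{proof}

\subsection{Long-time existence}

\begin{lemma}\label{Immortal}
Every solution exists for all $\tau\geq0$. For each $k$, the $C^{k}$ norms of $u$, $p$, and $R$ with respect to $g(\tau)$ are bounded independently of $\tau$.
\end{lemma}

\begin{proof}
Suppose that $\mathbf{\bar g}(t)$ becomes singular in finite time. Choose $(q_i,t_i)$ such that $Q_i=|\Rm|(q_i,t_i)\rightarrow\infty$ is the maximum of $|\Rm|$ up to time $t_i$. Lift to $\widetilde\M$ and dilate by $Q_i$ about these points. Passing to a cover does not decrease volumes of balls, so Perelman's noncollapsing theorem applies \cite{Perelman, KL}. A subsequence converges smoothly to an orientable $\kappa$-solution, that is, a complete, nonflat, noncollapsed ancient solution with bounded nonnegative curvature. Let $\mathcal{N}$ be its final time slice.

By Lemma~\ref{ubound}, the Killing fields $Q_i^{-1/2}X$ have lengths bounded above and below in the dilated metrics. A subsequence converges smoothly to a Killing field $X_\infty$ on $\mathcal{N}$. The functions $Q_i^{1/2}(y(\cdot,t_i)-y(q_i,t_i))$ are uniformly Lipschitz. They subconverge to a function that increases at unit rate along the orbits of $X_\infty$. So these orbits are unbounded, and the isometry group of $\mathcal{N}$ is noncompact.

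A complete manifold of nonnegative curvature with noncompact isometry group splits off a line \cite[\S6]{CG}. By the strong maximum principle and the classification of two-dimensional $\kappa$-solutions \cite[Corollary~40.1]{KL}, $\mathcal{N}$ is a round cylinder $\mathbb{R}\times\mathcal{S}^{2}$. Since its orbits are unbounded, $X_\infty$ is a nonzero translation plus a rotation. It is therefore transverse to $\{0\}\times\mathcal{S}^{2}$. For large $i$, we obtain a sphere in $\widetilde\M$ transverse to $X$. Its projection to $\widetilde\B\approx\mathbb{R}^{2}$ is a local diffeomorphism, which is impossible.

By \cite[Corollary~1.2]{Bamler}, every nonsingular immortal Ricci flow on a closed $3$-manifold satisfies $|\Rm|\leq C/t$. By Shi's estimates \cite{Shi}, all covariant derivatives of the curvature of $\mathbf{g}(\tau)$ are then uniformly bounded. Lemmas~\ref{ubound} and~\ref{Killing} complete the proof.
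\end{proof}

\subsection{Decay of the defect}

Let a superscript $\circ$ denote the trace-free part. Equation \eqref{flow-g} says that
\begin{equation}\label{split}
\partial_\tau g=(p^{2}-S)\,g+2(du\otimes du)^{\circ},\qquad\partial_\tau\dm=(p^{2}-S)\,\dm.
\end{equation}
We insert $v=\partial_\tau g$ into the variation formula $\partial_\tau R=-\Delta\tr v+\dv\dv v-K\tr v$, and we use
\[
2\dv\dv(du\otimes du)=2(\Delta u)^{2}+2\langle\nabla u,\nabla\Delta u\rangle+\Delta|\nabla u|^{2}.
\]
This gives the first equation below. The second follows from \eqref{split} and \eqref{flow-u}:
\begin{align}
\partial_\tau R&=\Delta S-\Delta p^{2}+2(\Delta u)^{2}+2\langle\nabla u,\nabla\Delta u\rangle+R(S-p^{2}),\notag\\
\partial_\tau|\nabla u|^{2}&=(S-p^{2})|\nabla u|^{2}-|\nabla u|^{4}+2\langle\nabla u,\nabla\Delta u\rangle-\langle\nabla u,\nabla p^{2}\rangle.\label{gradu}
\end{align}
Subtracting, we find that
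\begin{equation}\label{Seq}
\partial_\tau S=\Delta S+(S-2)(S-p^{2})+|\nabla u|^{4}+2(\Delta u)^{2}-\Delta p^{2}+\langle\nabla u,\nabla p^{2}\rangle.
\end{equation}
For $p=0$, these are rescaled forms of identities in \cite{List} and \cite[\S2]{LS}. For $p\neq0$, the term $\Delta p^{2}$ obstructs the maximum principle, so we work in $L^{1}$. The terms involving $p$ will be controlled by
\[
\cR=\int_\B|p|\left(4|\Delta p|+2|p|+6|\nabla u||\nabla p|\right)\dm.
\]

\begin{lemma}\label{Monotone}
For all $\tau$, one has
\begin{equation}\label{L1}
\int_\B e^{-u}|p|\,\dm\leq e^{-\tau}\int_\B e^{-u_0}|p_0|\,\dm_0.
\end{equation}
The function $\cH$ is locally Lipschitz, and $d\cH/d\tau\leq-\cD+\cR$ almost everywhere.
\end{lemma}

\begin{proof}
We use Kato's inequality in the following form. Let $a$ be a constant, $Z$ a vector field, and $F$ a function. If
\[
\partial_\tau(f\,\dm)=\left(\Delta f+\dv(fZ)-af+F\right)\dm,
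\]
then for almost every $\tau$,
\[
\frac{d}{d\tau}\int|f|\,\dm\leq-a\int|f|\,\dm+\int|F|\,\dm.
\]
To see this, differentiate $\int(f^{2}+\sigma^{2})^{1/2}\,\dm$, integrate by parts, and let $\sigma\rightarrow0$.

First take $f=e^{-u}p$, so that $dA=f\,\dm$. The exterior derivative of \eqref{flow-A} is
\begin{equation}\label{feq}
\partial_\tau(f\,\dm)=\left(\Delta f+2\dv(f\nabla u)-f\right)\dm.
\end{equation}
This proves \eqref{L1}. Next, \eqref{split} and \eqref{Seq} give
\[
\partial_\tau(S\,\dm)=\left(\Delta S-2S+|\nabla u|^{4}+2(\Delta u)^{2}+2p^{2}-\Delta p^{2}+\langle\nabla u,\nabla p^{2}\rangle\right)\dm,
\]
while \eqref{split} and \eqref{gradu} give
\[
\frac{dE}{d\tau}=-\int_\B\left(|\nabla u|^{4}+2(\Delta u)^{2}+\langle\nabla u,\nabla p^{2}\rangle\right)\dm.
\]
Apply Kato's inequality to $S$ and add $2\,dE/d\tau$. This yields
\[
\frac{d\cH}{d\tau}\leq-\cD+\int_\B\left(|\Delta p^{2}|+2p^{2}+3|\langle\nabla u,\nabla p^{2}\rangle|\right)\dm.
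\]
Since $\int|\nabla p|^{2}=-\int p\Delta p$, one has $\int|\Delta p^{2}|\leq4\int|p\Delta p|$. So the last integral is at most $\cR$.
\end{proof}

By Lemma~\ref{Immortal} and \eqref{L1}, every solution admits a constant $\eta\geq0$ such that
\begin{equation}\label{eta}
\cR(\tau)\leq\eta e^{-\tau}\qquad(\tau\geq0).
\end{equation}
For a warped product, one may take $\eta=0$. Define
\[
\cH_\eta=\cH+2\eta e^{-\tau}\qquad\text{and}\qquad\cD_\eta=\cD+\eta e^{-\tau}.
\]
Note that $\int p^{2}\,\dm\leq\cR\leq\cD_\eta$.

\begin{lemma}\label{Decay}
Suppose that \eqref{eta} holds, that $\osc u\leq L$ for all $\tau$, and that $\cH_\eta(0)\leq B$. Then $d\cH_\eta/d\tau\leq-\cD_\eta$, and there is $C=C(\gamma,L,B)$ such that
\[
\int_\tau^\infty\cD_\eta\leq\cH_\eta(\tau)\leq\frac{C}{\tau^{2}}\qquad\text{and}\qquad\int_0^\infty\cD_\eta^{1/2}\leq C\,\cH_\eta(0)^{1/4}.
\]
\end{lemma}

\begin{proof}
The differential inequality follows from Lemma~\ref{Monotone}. In particular, $\cH_\eta\leq B$ for all time, so \eqref{Loj2} gives $\cH_\eta^{3/2}\leq C\cD_\eta$. While $\cH_\eta>0$, it follows that
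\[
\frac{d}{d\tau}\cH_\eta^{-1/2}\geq c\qquad\text{and}\qquad-\frac{d}{d\tau}\cH_\eta^{1/4}\geq\frac14\cH_\eta^{-3/4}\cD_\eta\geq c\,\cD_\eta^{1/2}.
\]
If $\cH_\eta$ ever vanishes, then it and $\cD_\eta$ vanish from that time on. Integration gives the result.
\end{proof}

\subsection{Convergence of rescaled flow}

\begin{proof}[Proof of Theorem~\ref{Convergence}]
Constants here may depend on the solution. By Lemma~\ref{Immortal}, we may fix $\kappa$ with $|K|\leq\kappa$ for all time. We write $h(\tau)$ for the hyperbolic metric conformal to $g(\tau)$. For an essential simple closed curve $\alpha$, we write $\ell_\alpha$ for the length of the $h(\tau)$-geodesic in its class. Lemma~\ref{Decay} shows that $\cH=\mathcal{O}(\tau^{-2})$. The rest of the proof has five steps.

\textsc{Step 1.} We show that the velocity is integrable in time at thick points. Let $V=(\partial_\tau g,\partial_\tau u,p)$. By Lemma~\ref{Immortal}, $V$ is uniformly bounded in every $C^{k}$ norm. Since $S$ and $p$ are bounded, \eqref{split} and \eqref{flow-u} give $\|V\|_{L^{2}}^{2}\leq C\cD_\eta$. Interpolation on a geodesic ball between $L^{2}$ and $C^{m}$, with $m$ large, shows that
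\begin{equation}\label{pointwise}
|\nabla^{k}V|(z,\tau)\leq C(k,\iota)\,\cD_\eta(\tau)^{2/5}\qquad\text{whenever }\inj_{g(\tau)}(z)\geq\iota.
\end{equation}
By H\"older's inequality and Lemma~\ref{Decay}, $\int_T^{2T}\cD_\eta^{2/5}\leq T^{3/5}(CT^{-2})^{2/5}$. Summing over dyadic intervals gives
\begin{equation}\label{tail}
\int_T^\infty\cD_\eta^{2/5}\leq CT^{-1/5}.
\end{equation}

\textsc{Step 2.} We show that points which are thick at a late time remain thick. Recall from \cite{CGT} that if $|K|\leq\kappa$, then a lower bound for the area of a ball of bounded radius gives a lower bound for the injectivity radius at points within a bounded distance of it.

Suppose that $\inj_{g(T)}(z)\geq\iota$, and let $O$ be the unit $g(T)$-ball about $z$. Its area is at least $c(\iota)$. As long as $g(T)/2\leq g(\tau)\leq2g(T)$ on $O$, the set $O$ has $g(\tau)$-diameter at most $3$ and area at least $c(\iota)/2$. So $\inj_{g(\tau)}\geq\iota'(\iota)>0$ on $O$. Then \eqref{pointwise} and \eqref{tail} give
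\begin{equation}\label{bilip}
e^{-C(\iota)T^{-1/5}}g(T)\leq g(\tau)\leq e^{C(\iota)T^{-1/5}}g(T)\qquad\text{on }O.
\end{equation}
If $T\geq T(\iota)$ is large, a continuity argument shows that \eqref{bilip} holds for all $\tau\geq T$.

Thus all covariant derivatives of $V$ are integrable in time on $O$. Hence $g$ and $u$ converge in $C^\infty(O)$. By \eqref{flow-A} and \eqref{pointwise}, $\partial_\tau A+A$ is $\mathcal{O}(\cD_\eta^{2/5})$ in each $C^{k}(O)$, so $A\rightarrow0$. Define
\[
\cU=\Bigl\{z\in\B:\limsup_{\tau\rightarrow\infty}\inj_{g(\tau)}(z)>0\Bigr\}.
\]
We have shown that $\cU$ is open and contains $\{\inj_{g(T)}\geq\iota\}$ for all $T\geq T(\iota)$. We have also shown that $(g,A,u)$ converges in $C^\infty_{\mathrm{loc}}(\cU)$ to a limit $(g_\infty,0,u_\infty)$, and that the injectivity radius is bounded below on compact subsets of $\cU$, uniformly in time. Since $\cH\rightarrow0$, the metric $g_\infty$ is hyperbolic and $u_\infty$ is locally constant.

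\textsc{Step 3.} We prove that $g_\infty$ is complete and has area $2\pi|\chi|$. Let $z\in\cU$ and $\rho>0$. By \cite{CGT}, the injectivity radius on the closed $g(T)$-ball of radius $\rho$ about $z$ has a lower bound independent of $T$. For large $T$, Step~2 shows that this compact ball lies in $\cU$ and that $g_\infty\geq g(T)/2$ on it. It therefore contains the $g_\infty$-ball of radius $\rho/2$ about $z$. This proves completeness.

By \eqref{GB} and Fatou's lemma, $\Area(\cU,g_\infty)\leq2\pi|\chi|$. For the reverse inequality, let $\iota$ be small and suppose that $\inj_{g(T)}(z)<\iota$. Then there is a simple geodesic loop at $z$ of length less than $2\iota$. If it bounded a disc, Gauss--Bonnet would show that the disc has total curvature at least $\pi$. This is impossible for large $T$, because
\begin{equation}\label{Kplus}
\int_\B\max\{K,0\}\,\dm\leq\cH\rightarrow0.
\end{equation}
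So the loop is essential, and Lemma~\ref{Schwarz} gives $\inj_{h(T)}(z)<\sqrt\kappa\,\iota$. By \eqref{thin} and Lemma~\ref{Schwarz}, the set $\{\inj_{g(T)}<\iota\}$ has $g(T)$-area at most $C\iota+\cH(T)$. Its complement lies in $\cU$ and satisfies \eqref{bilip}. Letting $T\rightarrow\infty$ and then $\iota\rightarrow0$, we get $\Area(\cU,g_\infty)\geq2\pi|\chi|$.

\textsc{Step 4.} We identify $\Gamma$. By Step~3, $\cU$ has finitely many components and cusps, and $\chi(\cU)=\chi$. Let $\cC$ be the compact surface obtained by cutting off the cusps along horocycles of length $1$. The closures of the components of $\B\setminus\cC$ are surfaces with boundary whose Euler characteristics sum to zero.

None of them is a disc. Indeed, the boundary of such a disc would have total geodesic curvature tending to $\pm1$ with respect to $g(\tau)$, and Gauss--Bonnet would contradict \eqref{Kplus}. So they are all annuli. Every component of $\cC$ has negative Euler characteristic, so the cores of the annuli form a multicurve $\Gamma$. Thus $\cU$ is obtained by pinching $\Gamma$.

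Each $\alpha\in\Gamma$ is isotopic to arbitrarily short horocycles of $g_\infty$. Since $h\leq\kappa g$, it follows that $\ell_\alpha\rightarrow0$. The projection $\M\rightarrow\B$ is a Riemannian submersion, so the collar theorem gives
\begin{equation}\label{diamlower}
(2t)^{-1/2}\diam(\M,\mathbf{\bar g}(t))\geq\diam(\B,g)\geq\kappa^{-1/2}\log(1/\ell_\alpha)\rightarrow\infty.
\end{equation}
If $\Gamma=\emptyset$, then $g(\tau)$ converges on $\B$ and the fibers have bounded length, so the diameter is $\mathcal{O}(t^{1/2})$. This proves (1) and (2).

We also claim that there is $\varepsilon_1\in(0,\ell_0]$ such that, for large $\tau$, every short geodesic with $\ell_\alpha<\varepsilon_1$ is isotopic to a curve of $\Gamma$. The band $\Omega_\alpha$ has conformal modulus at least $1/\ell_\alpha$ and bounded $g$-area. By the length--area inequality, one of its circles $r=\mathrm{const}$ has $g$-length at most $C\ell_\alpha^{1/2}$. If $\varepsilon_1$ is small, this essential circle cannot meet $\cC$, where the injectivity radius is bounded below. So it lies in one of the annuli and is isotopic to its core.

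\textsc{Step 5.} We prove (3). Let $Z$ be the annulus containing $\alpha\in\Gamma$. It lifts to the cyclic cover of $(\B,h)$ determined by $\alpha$, so its modulus is at most $\pi/\ell_\alpha$. By hypothesis, for large $\tau$ the ranges of $u$ on the two boundary circles of $Z$ are separated by a fixed $\delta>0$. Dirichlet's principle gives
\begin{equation}\label{ellE}
E\geq\delta^{2}\ell_\alpha/\pi.
\end{equation}
By the claim in Step~4, $\lambda(\varepsilon_1)\leq C\cH$ for large $\tau$. (If $\Gamma=\emptyset$, then $\lambda(\varepsilon_1)=0$.) So \eqref{Loj1} with $\varepsilon=\varepsilon_1$ gives $\cH_\eta\leq C\cD_\eta$. By Lemma~\ref{Decay}, $\cH_\eta\leq Ce^{-c\tau}$.

H\"older's inequality on unit time intervals now replaces the right side of \eqref{tail} by $Ce^{-cT}$, with a smaller $c>0$. Step~2 then gives exponential convergence. Finally, \eqref{ellE} shows that $\ell_\alpha\leq Ce^{-c\tau}$, and \eqref{diamlower} becomes \eqref{diam}.
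\end{proof}

\begin{remark}\label{noloss}
Since $u$ is bounded and no area is lost in the limit, every continuous function $\zeta$ satisfies
\[
\int_\B\zeta(u)\,\dm\rightarrow\int_{\cU}\zeta(u_\infty)\,\dm_\infty.
\]
\end{remark}

\section{Stability and degeneration}\label{Uniform}

\subsection{Tame solutions}

The constant in Bamler's theorem is not effective. To compare a limit with its initial data, we use a class of solutions for which the constants depend only on the genus.

\begin{definition}
A solution is \emph{tame} if $S\geq-1$ for all $\tau$, the values of $u$ stay in a fixed interval of length $1$, and \eqref{eta} holds for some $\eta$ with $\cH_\eta(0)\leq1$.
\end{definition}

\begin{lemma}\label{Drift}
There is $C=C(\gamma)$ such that every tame solution has the following properties.
\begin{enumerate}
\item For each essential simple closed curve $\alpha$, the total variation of $\min\{\ell_\alpha,1\}^{1/2}$ on $0\leq\tau<\infty$ is at most $C\cH_\eta(0)^{1/4}$.
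\item For each smooth function $\zeta$, with the supremum taken over the range of $u$,
\[
\left|\frac{d}{d\tau}\int_\B\zeta(u)\,\dm\right|\leq\|\zeta'(u)\|_{L^{2}}\,\cD_\eta^{1/2}+C\sup(|\zeta|+|\zeta'|)\,\cD_\eta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{split}, the velocity of the conformal class of $g$ is represented by a Beltrami differential of modulus at most $C|\nabla u|^{2}$. Its Weil--Petersson norm is at most the $L^{2}(h)$ norm of this representative. Since $S\geq-1$, one has $K\geq-3/2$, and hence $h\leq3g/2$. So the Weil--Petersson speed is at most $C\cD^{1/2}$.

By Wolpert's estimate \cite[Lemma~3.12]{Wolpert}, the Weil--Petersson gradient of $\ell_\alpha$ has norm at most $C\ell_\alpha^{1/2}$ wherever $\ell_\alpha\leq1$. Statement (1) now follows from Lemma~\ref{Decay}. Statement (2) follows from
\[
\frac{d}{d\tau}\int_\B\zeta(u)\,\dm=\int_\B\left\{\zeta'(u)\left(\Delta u-\tfrac12p^{2}\right)+\zeta(u)(p^{2}-S)\right\}\dm.\qedhere
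\]
\end{proof}

The next lemma supplies tame solutions on nontrivial bundles. It requires no lower bound on the injectivity radius.

\begin{lemma}\label{Bootstrap}
For every $\Lambda\geq1$, there is $\delta_0=\delta_0(\Lambda)\in(0,1)$ with the following property. Suppose that $|S|\leq1$ and $|\nabla^{j}\Rm|\leq\Lambda$ for $j\leq2$ at $\tau=0$. Suppose also that the values of $u$ stay in a fixed interval of length $\delta_0$ for all $\tau$. Then $|S|\leq1$ for all $\tau$, and \eqref{eta} holds with $\eta=C\int_\B|p_0|\,\dm_0$ for a universal constant $C$.
\end{lemma}

\begin{proof}
Let $[0,T)$ be the maximal interval on which $\mathbf{g}$ satisfies $|\Rm|<100\Lambda$. The doubling-time estimate gives $T\geq T_0(\Lambda)>0$. The derivative estimates for Ricci flow, together with the initial bounds, give $|\nabla^{j}\Rm|\leq C(\Lambda)$ on $[0,T)$ for $j\leq2$. By Lemma~\ref{Killing}, $\nabla u$ and $p$ are bounded in $C^{3}$, and $S$ is bounded. By \eqref{feq}, \eqref{split}, and \eqref{flow-u}, $\partial_\tau p$ is bounded as well. All these bounds depend only on $\Lambda$.

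Let $o(1)$ denote quantities that tend to zero with $\delta_0$, uniformly on $\B\times[0,T)$ and at a rate depending only on $\Lambda$. Every tensor field $Y$ satisfies $\sup|\nabla Y|^{2}\leq C\sup|Y|\sup|\nabla^{2}Y|$, as one sees by restricting it to geodesics. Hence $\nabla u$ and $\nabla^{2}u$ are $o(1)$.

Integrating \eqref{flow-u} over any subinterval of $[0,T)$ of length $\sqrt{\delta_0}$ shows that the time average of $p^{2}$ there is $o(1)$. Since $\partial_\tau p$ is bounded, $p=o(1)$. By interpolation, $\nabla p$ and $\nabla^{2}p$ are $o(1)$. So \eqref{Seq} becomes
\[
\partial_\tau S=\Delta S+S(S-2)+o(1).
\]
For small $\delta_0$, the maximum principle preserves $|S|\leq1$. Thus $|K|\leq3/2+o(1)$.

The curvature of $\mathbf{g}$ is a universal polynomial in $K,\nabla u,\nabla^{2}u,p,\nabla p$. It reduces to the curvature of a product when the last four vanish. So $|\Rm|\leq10$ on $[0,T)$ if $\delta_0$ is small, and therefore $T=\infty$. Finally, for small $\delta_0$ we have $\cR\leq\int|p|\,\dm$, and \eqref{L1} gives the stated value of $\eta$.
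\end{proof}

\subsection{Convergence and degeneration of warped products}

\begin{proof}[Proof of Theorem~\ref{Criteria}]
By \eqref{L1}, $p$ remains zero, so we may take $\eta=0$. The maximum principle, applied to \eqref{flow-u} and \eqref{Seq}, preserves the bounds on $u$ and the inequality $S\geq-1$. So the solution is tame.

The systole of a closed hyperbolic surface of genus $\gamma$ is bounded above in terms of $\gamma$. Hence $\min\{\ell,1\}\geq c(\gamma)\ell$. If the constant in hypothesis (1) is large, Lemma~\ref{Drift}(1) bounds every $\ell_\alpha$ away from zero for all time. Since $\ell_\alpha\rightarrow0$ for each $\alpha\in\Gamma$, we conclude that $\Gamma=\emptyset$.

For (2), suppose that $u_\infty$ equals a constant $c$, and set $Y(\tau)=\int_\B(u-c)^{2}\,\dm$. By Remark~\ref{noloss}, $Y\rightarrow0$. Since $|u-c|\leq1$, Lemma~\ref{Drift}(2) gives $|Y'|\leq2Y^{1/2}\cD^{1/2}+C\cD$. Integrating from any time to infinity and using Lemma~\ref{Decay}, we obtain
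\[
\sup Y\leq C(\sup Y)^{1/2}\cH_0^{1/4}+C\cH_0.
\]
Hence $Y(0)\leq C\cH_0^{1/2}$. This contradicts hypothesis (2) if the constant there is large. So $u_\infty$ is not constant, $\cU$ is disconnected, and $\Gamma\neq\emptyset$.
\end{proof}

\begin{remark}
Cusps can also form with $u_\infty$ constant. Fix a small $\ell$ in Example~\ref{step}. Consider the set of $\delta\in[0,1]$ for which $\Gamma=\emptyset$ and the set for which $u_\infty$ is not constant. These sets are disjoint, and they are nonempty by Theorem~\ref{Criteria}. They are also open: a solution of either kind satisfies the corresponding strict inequality in Theorem~\ref{Criteria} at a late time, and then so do nearby solutions. Since $[0,1]$ is connected, some $\delta$ belongs to neither set.
\end{remark}

\subsection{Degeneration on arbitrary bundles}

\begin{proof}[Proof of Theorem~\ref{Degeneration}]
Let $\B_1,\ldots,\B_m$ be the components of $\B\setminus\Gamma_0$. The proof has three steps.

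\textsc{Step 1.} We construct the initial data. Extend $\Gamma_0$ to a pants decomposition. For $\ell<\ell_0$, let $h$ be a hyperbolic metric in which the curves of $\Gamma_0$ are geodesics of length $\ell$ and the other pants curves have length $1$. Any other simple closed geodesic crosses the collar of a pants curve. So every simple closed geodesic not in $\Gamma_0$ has length at least $1$.

Let $\psi:\B\rightarrow[0,1]$ equal $j/m$ on $\B_j$ outside the bands $\Omega_\alpha$, $\alpha\in\Gamma_0$. In each band, let $\psi$ be a smooth function of $r$ chosen independently of $\ell$. Then the derivatives of $\psi$ are bounded independently of $\ell$, and $\int|\nabla\psi|^{2}\,\dm_h\leq C\ell$.

Choose a connection $A_0$ with $dA_0=b\,\dm_h$, where the constant $b$ depends only on $\gamma$ and the Euler number. Its curvature has a primitive on $\widetilde\B$ with $|\beta|=|b|$. Take
\[
g_0=h,\qquad u_0=\delta\psi-a,
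\]
where $0<\delta\leq1$ and $a$ is so large that $|b|e^{1-a}\leq1$. Then $p_0=be^{u_0}$. There is $\Lambda$, independent of $\ell$, $\delta$, and $a$, such that $|\nabla^{j}\Rm|<\Lambda$ for $j\leq2$. Fix $\delta<\delta_0(\Lambda)$ so small that $|S|=\delta^{2}|\nabla\psi|^{2}<1$ initially.

By Lemma~\ref{ubound}, $u$ stays in an interval of length
\[
\delta+\tfrac12\log(1+b^{2}e^{-2a}).
\]
This is less than $\delta_0$ if $a$ is large. Lemma~\ref{Bootstrap} then applies and gives
\[
\cH_\eta(0)\leq C(\ell+|b|e^{-a}).
\]
Taking $\ell$ small and $a$ large, we obtain a tame solution with $\cH_\eta(0)$ as small as we please.

\textsc{Step 2.} We determine the limit. Choose smooth functions $\zeta_1,\ldots,\zeta_m:\mathbb{R}\rightarrow[0,1]$ with disjoint supports such that $\zeta_j(\delta j/m-a)=1$. Their $C^{1}$ norms can be bounded in terms of $\delta$ and $m$ alone. Each $\B_j$ has area at least $2\pi$, so for small $\ell$,
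\[
\int_\B\zeta_j(u_0)\,\dm_0\geq2\pi-C\ell>\pi.
\]
By \eqref{GB} and Lemmas~\ref{Decay} and~\ref{Drift}(2), this integral changes by at most $C(\gamma,\delta)\cH_\eta(0)^{1/4}$ over all time. We may assume that this bound is less than $1$. By Remark~\ref{noloss}, $u_\infty$ takes a value in the support of each $\zeta_j$. So $u_\infty$ takes at least $m$ values, and $\cU$ has at least $m$ components.

On the other hand, if $\cH_\eta(0)$ is small, Lemma~\ref{Drift}(1) shows that $\ell_\alpha\geq1/4$ for all time whenever $\alpha$ is not isotopic to a curve of $\Gamma_0$. Hence $\Gamma$ is isotopic to a subset of $\Gamma_0$. By hypothesis, the complement of any proper subset of $\Gamma_0$ has fewer than $m$ components. So $\Gamma$ is isotopic to $\Gamma_0$, and $u_\infty$ takes different values on the $m$ components of $\cU$. Theorem~\ref{Convergence}(3) now gives \eqref{diam}.

\textsc{Step 3.} We check openness. Under a $C^\infty$-small invariant perturbation of the initial metric, the connection changes by a small $1$-form on $\B$, which we add to $\beta$. All hyperbolic lengths change by factors uniformly close to $1$. The initial curvature bounds, the interval given by Lemma~\ref{ubound}, and the quantities $\sup|S|$, $\cH_\eta(0)$, and $\int\zeta_j(u_0)\,\dm_0$ all vary continuously. The estimates of Steps~1 and~2 hold with room to spare, so they remain valid for all sufficiently small perturbations.
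\end{proof}

\begin{thebibliography}{99}

\bibitem{Bamler} R.~H. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow: introduction}, Geom. Topol. \textbf{22} (2018), 757--774; arXiv:1411.6658.

\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Progress in Mathematics 106, Birkh\"auser, 1992.

\bibitem{BR} R. Buzano and M. Rupflin, \emph{Smooth long-time existence of harmonic Ricci flow on surfaces}, arXiv:1510.03643.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem{CGT} J. Cheeger, M. Gromov, and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{Gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991), 263--292.

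\bibitem{GW} Y. Guo and X. Wang, \emph{Long-time behavior of the $\alpha$-Ricci flow on the 2-torus}, arXiv:2610.19273.

\bibitem{IK} T. Ilmanen and D. Knopf, \emph{A lower bound for the diameter of solutions to the Ricci flow with nonzero $H^1(M^n;\mathbb{R})$}, Math. Res. Lett. \textbf{10} (2003), 161--168.

\bibitem{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008), 2587--2855.

\bibitem{Knopf} D. Knopf, \emph{Convergence and stability of locally $\mathbb{R}^N$-invariant solutions of Ricci flow}, J. Geom. Anal. \textbf{19} (2009), 817--846; arXiv:0711.3859.

\bibitem{KRT} J. Kohout, M. Rupflin, and P.~M. Topping, \emph{Uniqueness and nonuniqueness of limits of Teichm\"uller harmonic map flow}, arXiv:1909.06422.

\bibitem{List} B. List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. \textbf{16} (2008), 1007--1048.

\bibitem{Lott10} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010), 485--534.

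\bibitem{Lott26} J. Lott, \emph{Under Ricci flow, a 3-torus goes flat}, arXiv:2608.30027.

\bibitem{LS} J. Lott and N. \v{S}e\v{s}um, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. \textbf{89} (2014), 1--32; arXiv:1102.4384.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SWY} R. Schoen, S. Wolpert, and S.-T. Yau, \emph{Geometric bounds on the low eigenvalues of a compact surface}, Proc. Sympos. Pure Math. \textbf{36} (1980), 279--285.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{Streets} J. Streets, \emph{Ricci--Yang--Mills flow on surfaces and pluriclosed flow on elliptic fibrations}, arXiv:2102.09538.

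\bibitem{Williams} M.~B. Williams, \emph{Stability of solutions of certain extended Ricci flow systems}, arXiv:1301.3945.

\bibitem{Wolpert} S.~A. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. \textbf{79} (2008), 277--334.

\bibitem{Wood} H. Wood, \emph{Ricci flows and bracket flows on twisted principal bundles}, arXiv:2611.02477.

\end{thebibliography}
\end{document}
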